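\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{Minimizing a Sum of $s$ Convex Functions with\\ $\tilde O(sd+d^2)$ Bits of Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much information is needed to minimize a sum of $s$ Lipschitz convex functions of $d$ variables over an intersection of $s$ convex sets, when each query concerns one function or one set. Cutting-plane methods use $\tilde O(d^2)$ bits for $s=1$ and $\tilde O(sd^2)$ bits in general. We give a randomized algorithm that makes only $\tilde O(sd+d^2)$ binary queries. Its dependence on the accuracy is polylogarithmic, it assumes no smoothness, and it accesses the functions only by comparing their values with thresholds. Up to logarithmic factors, this determines the zeroth-order complexity of convex finite sums for all $s$ and $d$. For $s\ge d$ it also determines the bit complexity, and the communication complexity of distributed convex optimization on a blackboard: the average machine has to send only about as many bits as there are in one gradient. In contrast, the number of calls to a full first-order oracle has no such additive bound. We show that it is $\tilde\Omega(s\sqrt d)$.
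\end{abstract}

\section{Introduction}

We consider convex optimization problems that are given in $s$ pieces,
\begin{equation}\label{eq:problem}
\min\Big\{F(x)=\sum_{i=1}^s f_i(x)\;:\;x\in C=[-R,R]^d\cap C_1\cap\dots\cap C_s\Big\},
\end{equation}
where each $f_i:\R^d\to\R$ is convex and each $C_i\subseteq\R^d$ is closed and convex. A piece $(f_i,C_i)$ may be a scenario of a stochastic program, a block of training data, or the private input of one machine. An \emph{$\eps$-approximate solution} is a point of $C$ whose value is within $\eps$ of the optimal value $F^\star$.

For a single piece, the cost of cutting-plane methods is easy to describe. They need about $d$ subgradients or separating hyperplanes, and each takes about $d$ bits to write down. Basu, Kerger and Molinaro~\cite{BKM} recently proved that, for two natural binary oracles, the resulting $d^2$ bits cannot be avoided. With $s$ pieces, a subgradient of $F$ has to be assembled from $s$ subgradients, and the same methods use about $sd^2$ bits. The subgradients of the pieces can cancel almost completely, and without smoothness all of them can jump from one iterate to the next. It is therefore not clear that any can be skipped. We address the following question.
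\begin{quote}
Does the quadratic cost of convex optimization have to be paid once for every piece, or only once?
\end{quote}

We use the inner product oracle of~\cite{BKM}, together with the threshold queries for function values suggested there.

\begin{definition}\label{def:oracle}
The class $\cI=\cI_{s,d,R,\rho,M}$ consists of the instances of~\eqref{eq:problem} in which each $f_i$ is $M$-Lipschitz in the Euclidean norm, $|f_i(0)|\le MR$, and $C$ is empty or contains an $\ell_\infty$ ball of radius $\rho$. Each set $C_i$ comes with an arbitrary \emph{first-order map} $\cG_i$. It satisfies $\cG_i(z)=0$ for $z\in C_i$, while for $z\notin C_i$ the vector $\cG_i(z)$ is nonzero and $\ip{\cG_i(z)}{x-z}<0$ for all $x\in C_i$. A \emph{binary query} is one of the following.
\begin{itemize}
\item A \emph{threshold query} $(i,z,t)$ asks whether $f_i(z)>t$.
\item An \emph{inner product query} $(i,z,w)$ asks whether $\ip{w}{\cG_i(z)}>0$.
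\end{itemize}
\end{definition}

\begin{definition}
The \emph{randomized information complexity} of a class of instances, for a given type of query, is the least $Q$ for which some randomized algorithm makes at most $Q$ queries and succeeds on every instance with probability at least $2/3$. Success means returning an $\eps$-approximate solution, or correctly reporting that $C=\emptyset$.
\end{definition}

We also consider \emph{value queries}, which return $f_i(z)$ exactly, and \emph{full first-order queries}, which return $f_i(z)$ and a subgradient of $f_i$ at $z$. Finally, in the \emph{blackboard model} machine $i$ knows $(f_i,C_i)$. The machines share a random string and take turns writing bits on a common board until the board determines a solution. An algorithm with $Q$ binary queries gives a protocol with $Q$ bits, because all machines can simulate it and only the answers need to be written.

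Throughout, $0<\eps\le MR$ and $0<\rho\le R$. We put
\[
L=\log_2\Big(2sd\cdot\frac R\rho\cdot\frac{MR}{\eps}\Big),
\]
and the symbols $\tilde O$, $\tilde\Omega$, $\tilde\Theta$ hide fixed powers of $L$.

\subsection{Our contributions}

We begin with what is known for one piece.

\begin{theorem}[\cite{Protasov,BJKM}]\label{thm:known-ub}
Let $s=1$. If the feasible region is known, $\tilde O(d^2)$ value queries suffice to find an $\eps$-approximate solution. If the objective is constant, $\tilde O(d^2)$ inner product queries suffice.
\end{theorem}

\begin{theorem}[\cite{BKM,Kerger,ZZQL}]\label{thm:known-lb}
Let $s=1$.
\begin{enumerate}
\item[(a)] For $d\ge2$ and $\rho<R/(6d)$, deterministic algorithms need $\Omega(d^2)$ inner product queries to find a feasible point~\cite{BKM}.
\item[(b)] There is a constant $c>0$ such that minimizing an $M$-Lipschitz convex function over the Euclidean ball of radius $R$ to accuracy $cMR/\sqrt d$ needs $\tilde\Omega(d^2)$ value queries. This holds for deterministic~\cite{Kerger} and for randomized~\cite{ZZQL} algorithms.
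\end{enumerate}
\end{theorem}

Applying the methods behind Theorem~\ref{thm:known-ub} to $F$ gives $\tilde O(sd^2)$ queries. To our knowledge, no better bound with polylogarithmic dependence on $1/\eps$ was known for general convex pieces, whether for binary queries, value queries or blackboard communication. Our main result is that the quadratic cost is paid only once.

\begin{theorem}\label{thm:main}
The randomized information complexity of $\cI$ under binary queries is
\[
O\big((sd+d^2)\,L^4\big).
\]
In the algorithm that attains this bound, the threshold queries can be replaced by $O((sd+d^2)L^3)$ value queries. They can also be replaced by $O(sdL^3)$ value queries together with $O(sL+dL^2)$ full first-order queries.
\end{theorem}

Up to logarithms, the saving is a factor of $\min\{s,d\}$. In particular, a sum of $d$ convex functions can be minimized with essentially the same number of bits as a single function. The term $sd$ is the cost of reading one gradient from each piece, and it is needed even for linear functions.

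\begin{theorem}\label{thm:linear-lb}
Let $d$ be larger than an absolute constant and let $\eps\le MR/25$. Minimizing a sum of $s$ linear $M$-Lipschitz functions over $[-R,R]^d$ has randomized information complexity $\Omega(sd)$ in each of the following models:
\begin{enumerate}
\item[(i)] a query returns an exact value or an exact directional derivative of one $f_i$;
\item[(ii)] a query returns an arbitrary Boolean function of one $f_i$.
\end{enumerate}
\end{theorem}

Model (ii) includes blackboard protocols. Combining Theorems~\ref{thm:known-lb}(b), \ref{thm:main} and~\ref{thm:linear-lb} gives the following.

\begin{corollary}\label{cor:tight}
Let $d$ be large, $\rho\le R/\sqrt d$, and $\eps\le cMR/\sqrt d$ for a small constant $c$.
\begin{enumerate}
\item[(a)] For every $s\ge1$, the randomized complexity of~\eqref{eq:problem} with a known feasible region is $\tilde\Theta(sd+d^2)$, under value queries and under threshold queries.
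\item[(b)] For $s\ge d$, the randomized complexity of $\cI$ under binary queries and its blackboard communication complexity are both $\tilde\Theta(sd)$.
\end{enumerate}
\end{corollary}

Part (a) also holds if queries must lie in the feasible region. Our algorithm evaluates the functions only very near feasible points, so it can be run on a slightly shrunken copy of the region.

Theorem~\ref{thm:main} reads only $\tilde O(s+d)$ subgradients in full. One might hope that $\tilde O(s+d)$ oracle calls then suffice altogether. They do not.

\begin{theorem}\label{thm:calls}
There is a constant $c>0$ such that the following holds for large $d$, for $40\le s\le 2^{cd}$ and for $\eps\le MR/(8d)$. Minimizing a sum of $s$ convex $M$-Lipschitz functions over $[-R,R]^d$ has randomized information complexity
\[
\Omega\Big(s\sqrt{d/\log(sd)}\Big)
\]
under full first-order queries.
\end{theorem}

For $s=d$, then, at least $\tilde\Omega(d^{3/2})$ calls are necessary, although $\tilde O(d^2)$ bits suffice. Any method that reads a whole subgradient in each call uses $\tilde\Omega(d^{5/2})$ bits. So, unlike in the setting of~\cite{BKM}, discretizing a standard first-order method is polynomially suboptimal.

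The additive bound persists when some variables are integer.

\begin{corollary}\label{cor:mixed}
Let $R\ge1$, and let $f_1,\dots,f_s$ be convex and $M$-Lipschitz on $\R^n\times\R^d$ with $|f_i(0)|\le MR$. An $\eps$-approximate minimizer of their sum over $(\Z^n\times\R^d)\cap[-R,R]^{n+d}$ can be found with probability at least $2/3$ using
\[
2^n(sd+d^2)\cdot\big(n+\log(2sdMR^2/\eps)\big)^{O(1)}
\]
threshold queries.
\end{corollary}

\subsection{Related work}

The information complexity of convex optimization goes back to Nemirovski and Yudin~\cite{NY}. Binary first-order oracles were studied in~\cite{BJKM,BKM}.

For finite sums, variance reduction~\cite{JZ} gives the optimal dimension-free rates, as shown by Woodworth and Srebro~\cite{WS}. These rates are polynomial in $1/\eps$ or in a condition number. At high accuracy and without smoothness, the closest results are those of Dong, Jiang, Lee, Padmanabhan and Ye~\cite{DJLPY} and of Ghadiri et al.~\cite{GLPSWY}. If $f_i$ depends on only $d_i$ coordinates, the former use $\tilde O(\sum_i d_i)$ subgradients and the latter use $\tilde O(\sum_i d_i^2)$ bits on a blackboard. For general pieces these bounds are $\tilde O(sd)$ subgradients and $\tilde O(sd^2)$ bits.

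The communication complexity of convex optimization was introduced by Tsitsiklis and Luo~\cite{TL}. Korhonen and Alistarh~\cite{KA} prove a lower bound of order $sd$, with a logarithmic accuracy factor, for quadratics under point-to-point communication. Theorem~\ref{thm:linear-lb} is a simple counterpart for our models. Bounds better than $sd^2$ are known for structured problems such as regression~\cite{VWW,GLPSWY}, and sums of norms can be sparsified to $\tilde O(d)$ terms~\cite{JLLS}. For constraints alone an additive bound is easy, since one can test every set and read a single violated constraint. The difficulty in Theorem~\ref{thm:main} lies in the sum.

Our algorithm borrows several ideas. It uses stored subgradients as control variates, as SVRG does~\cite{JZ}, and renews them at a random time, as in~\cite{KHR}. It localizes the optimum by continuous exponential weights with sampled losses, as in bandit convex optimization~\cite{BLE}. It extracts subgradients from function values at randomly perturbed points, following Lee, Sidford and Vempala~\cite{LSV}.

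The new step is the control of the variance, which in~\cite{JZ} comes from smoothness. We maintain tangent planes that are nearly tight \emph{at the optimum}. The amount by which a new tangent plane exceeds a stored one is then a convex function that is small at the optimum. A large variance thus becomes information about where the optimum lies.

The proof of Theorem~\ref{thm:calls} combines a chain whose links have random owners, in the spirit of~\cite{WS}, with a version of the wall function of Bubeck, Jiang, Lee, Li and Sidford~\cite{BJLLS}.

\subsection{Future avenues}

We do not determine the number of full first-order queries. It lies between $\tilde\Omega(s\sqrt d+d)$ and $\tilde O(sd)$. We also do not settle the point-to-point communication model, in which a query point is paid for once per recipient. Randomization is used throughout our algorithm, and it is open whether a deterministic algorithm can attain $\tilde O(sd+d^2)$. Finally, as is usual in information complexity, we do not charge for computation, and we have not optimized the power of $L$.

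\section{Proofs}

We write $\|\cdot\|$ for the Euclidean norm, $e^j$ for the $j$-th unit vector, $t_+=\max\{t,0\}$, and $\KL$ for relative entropy with natural logarithms. We use two standard facts about a log-concave probability density $\mu$ on $\R^d$; see~\cite[Section~5]{LV}.
\begin{itemize}
\item[(F1)] Every closed halfspace that contains the centroid of $\mu$ has measure at least $1/e$.
\item[(F2)] For an absolute constant $c>0$, every affine function $u$ satisfies $\mu(|u|>t\,\E_\mu|u|)\le 2e^{-ct}$ for all $t\ge0$.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:main}}

By scaling, assume $M=R=1$, and let $B=[-1,1]^d$. The algorithm returns only points that it has tested for feasibility, and otherwise reports $C=\emptyset$. We may therefore assume $C\ne\emptyset$ in the analysis. Set
\[
\alpha=\frac{\eps}{10^4s\sqrt d},\qquad
\delta=\frac{\alpha\rho}{8\sqrt d},\qquad
\zeta=2\alpha s\sqrt d+2s\delta,\qquad
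D=d\ln\frac{2}{\alpha\rho}=O(dL).
\]
These choices give
\begin{equation}\label{eq:small}
16\zeta+20s\delta\sqrt d\le \eps/80 .
\end{equation}

\paragraph{Tangent planes from function values.}
The following lemma is a variant of an observation in~\cite{LSV}. It says that reading a whole tangent plane costs $d+1$ function values, whereas evaluating the plane at one point costs two.

\begin{lemma}\label{lem:fd}
Let $f$ be convex and $1$-Lipschitz, $p\in B$ and $\beta\in(0,1)$. Put $\kappa=\delta/(12d)$ and $\lambda=\beta\delta\kappa/d$, and let $\tilde f$ satisfy $|\tilde f-f|\le\lambda\kappa/2$. Draw $z$ uniformly from $p+[-\delta,\delta]^d$, let $g\in\partial f(z)$, and define
\begin{align*}
h(x)&=\tilde f(z)+\sum_{j=1}^d\frac{\tilde f(z+\lambda e^j)-\tilde f(z)}{\lambda}\,(x_j-z_j),\\
\hat h(x)&=\tilde f(z)+\frac{3d}{\lambda}\Big(\tilde f\big(z+\tfrac{\lambda}{3d}(x-z)\big)-\tilde f(z)\Big).
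\end{align*}
With probability at least $1-\beta$, the function $h$ is $2$-Lipschitz, and both $h(x)$ and $\hat h(x)$ are within $\delta$ of $f(z)+\ip g{x-z}$ for all $x\in B$.
\end{lemma}

\begin{proof}
Let $S_j=f(z+\lambda e^j)-2f(z)+f(z-\lambda e^j)\ge0$. As a function of $z_j$, it has the form $q(z_j)-q(z_j-\lambda)$ with $|q|\le\lambda$. Its integral over any interval is thus at most $2\lambda^2$, and $\E S_j\le\lambda^2/\delta$. By Markov's inequality, with probability at least $1-d\lambda/(\delta\kappa)=1-\beta$ we have $S_j\le\lambda\kappa$ for all $j$.

On this event, the nonnegative convex function $w\mapsto f(z+w)-f(z)-\ip gw$ is at most $\lambda\kappa$ at the points $\pm\lambda e^j$, and hence whenever $\|w\|_1\le\lambda$. For all such $w$,
\[
|\tilde f(z+w)-\tilde f(z)-\ip gw|\le2\lambda\kappa .
\]
So $\|\nabla h-g\|_\infty\le2\kappa$, and $h$ is $2$-Lipschitz. Since $\|x-z\|_1\le3d$ for $x\in B$, both errors are at most $6d\kappa+\lambda\kappa/2\le\delta$.
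\end{proof}

Applied to $f_i$, the lemma gives a $2$-Lipschitz affine function $h_i$ which, when $z\in B$, satisfies
\begin{equation}\label{eq:tangent}
h_i\le f_i+\delta\ \text{ on }B,\qquad h_i(z)\ge f_i(z)-\delta .
\end{equation}
We write $h=\sum_ih_i$.

\paragraph{References and their error.}
Let $x^\star$ be an optimal solution and let $y+[-\rho,\rho]^d\subseteq C$. For the analysis only, define
\[
x^\circ=(1-\alpha)x^\star+\alpha y,\qquad B^\circ=x^\circ+[-\alpha\rho/2,\alpha\rho/2]^d,
\]
and let $\nu$ be the uniform distribution on $B^\circ$. The cube $x^\circ+[-\alpha\rho,\alpha\rho]^d$ lies in $(1-\alpha)x^\star+\alpha C$. Hence $C$ contains the Euclidean ball of radius $\alpha\rho/2$ around each point of $B^\circ$, and $F\le F^\star+2\alpha s\sqrt d$ on $B^\circ$.

A \emph{reference} $(v;r_1,\dots,r_s)$ consists of a number $v\ge F^\star-s\delta$ and $2$-Lipschitz affine functions with $r_i\le f_i+\delta$ on $B$. With $r=\sum_ir_i$, these conditions give
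\begin{equation}\label{eq:chain}
r(x)\le F(x)+s\delta\le v+\zeta\qquad\text{for all }x\in B^\circ .
\end{equation}
The \emph{error} of the reference is the nonnegative number
\[
v-r(x^\circ)+2\zeta .
\]
If $z\in C$ and~\eqref{eq:tangent} holds, then $(h(z);h_1,\dots,h_s)$ is a reference. We denote its error by $\err(z)$. Since $h(z)\ge F(z)-s\delta$ and $h(x^\circ)\le F^\star+\zeta-s\delta$,
\begin{equation}\label{eq:gap}
\err(z)=h(z)-h(x^\circ)+2\zeta\ \ge\ F(z)-F^\star .
\end{equation}
Up to small terms, $\err(z)$ equals $\ip{\nabla F(z)}{z-x^\star}$. It bounds both the optimality gap at $z$ and the total amount by which the tangent planes at $z$ fall short at $x^\star$. The algorithm never learns the error of a reference.

\paragraph{One phase.}
A phase receives a reference $(v;r_1,\dots,r_s)$ and a scale $\Gamma\ge\eps/10$, and returns a new reference. It maintains a probability density $\mu$, which starts out uniform on $B$. Let $b\in(0,1)$ be a small absolute constant, fixed in Lemma~\ref{lem:drift}. The phase repeats the following iteration.

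\begin{enumerate}
\item Let $p$ be the centroid of $\mu$. Draw $z$ uniformly from $p+[-\delta,\delta]^d$ and test whether $z\in C$.
\item If $z\notin C$, find a unit vector $a$ with $\ip a{x-z}\le\delta$ for all $x\in C$. Condition $\mu$ on $\{x:\ip a{x-p}\le0\}$ and go to the next iteration.
\item If $z\in C$, let $h_1,\dots,h_s$ be the affine functions given by Lemma~\ref{lem:fd} at $z$. They are not read at this point. Put
\[
u_0=r-v,\qquad u_i=h_i-r_i\quad(1\le i\le s).
\]
Compute $N_0=\E_\mu|u_0|$, and find numbers $N_i\ge4\delta$ with
\begin{equation}\label{eq:N}
\E_\mu|u_i|\le N_i\le4\,\E_\mu|u_i|+8\delta\qquad(1\le i\le s).
\end{equation}
Let $N=\Gamma+N_0+N_1+\dots+N_s$.
\item Choose at most one index $i\in\{1,\dots,s\}$, taking $i$ with probability $N_i/N$, and read $h_i$. Define
\[
\ell=b\left(\frac{8u_0+|u_0|}{N}+\frac{8u_i+(u_i)_+}{N_i}\right),
\]
omitting the second term if no index was chosen. Multiply $\mu$ by $e^{-\ell}$ and normalize.
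\item With probability $\pi=b\Gamma/(DN)$, read all of $h_1,\dots,h_s$ and end the phase. In that case return $z$ and the reference $(h(z);h_1,\dots,h_s)$.
\end{enumerate}

Each loss $\ell$ is convex, so $\mu$ remains log-concave.

We first analyze an idealized process in which the estimates never fail. If the event of Lemma~\ref{lem:fd} fails for $f_i$, this process replaces $h_i$ by an exact tangent plane at $z$. If~\eqref{eq:N} fails, it replaces $N_i$ by $\E_\mu|u_i|+4\delta$. Our potential is
\[
\Psi=\KL(\nu\,\|\,\mu)\ge0,
\]
which equals $D$ at the start of the phase. Let $\mathcal E$ denote the error of the incoming reference.

\begin{lemma}\label{lem:drift}
The absolute constant $b$ can be chosen so that the following holds. In an iteration with $z\notin C$, the potential decreases by at least $b/16$. In an iteration with $z\in C$, conditionally on everything before step~4,
\[
\E[\Delta\Psi]\le-\frac b{16}-\frac{D\pi}{\Gamma}\Big(8\err(z)-2\mathcal E-\frac\Gamma4\Big).
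\]
\end{lemma}

\begin{proof}
Suppose $z\notin C$, and let $x\in B^\circ$. Then $x+\frac{\alpha\rho}2a\in C$, so
\[
\ip a{x-p}\le\delta+\delta\sqrt d-\alpha\rho/2<0 .
\]
The cut therefore keeps all of $B^\circ$. By (F1), $\Delta\Psi\le\ln(1-1/e)\le-b/16$.

Now suppose $z\in C$. Then $\Delta\Psi=\E_\nu\ell+\ln\E_\mu e^{-\ell}$. We have $|\ell|\le9b(|u_0|/N+|u_i|/N_i)$, and both ratios have mean at most $1$ under $\mu$. By (F2), there is an absolute constant $c_1$ with $\E_\mu[\ell^2e^{|\ell|}]\le c_1b^2$ for all sufficiently small $b$. Fix such a $b$ with $c_1b\le1/16$. The inequality $e^{-t}\le1-t+t^2e^{|t|}$ gives
\[
\Delta\Psi\le\E_\nu\ell-\E_\mu\ell+b/16 .
\]
Since $u_0+u_1+\dots+u_s=h-v$, averaging $\ell$ over the choice in step~4 gives the function
\[
\frac bN\big(8(h-v)+U\big),\qquad\text{where}\quad U=|u_0|+\sum_{i=1}^s(u_i)_+ .
\]
As $h$ is affine, it follows that
\begin{equation}\label{eq:drift}
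\E[\Delta\Psi]\le\frac b{16}-\frac bN\Big(8\big(h(p)-h(x^\circ)\big)+\E_\mu U-\E_\nu U\Big).
\end{equation}
We bound the three terms in the large parentheses.

First, $h$ is $2s$-Lipschitz and $\|z-p\|\le\delta\sqrt d$, so
\begin{equation}\label{eq:one}
h(p)-h(x^\circ)\ge\err(z)-2\zeta-2s\delta\sqrt d .
\end{equation}

Second, $U$ is large under $\mu$. For $i\ge1$, \eqref{eq:tangent} and $r_i(z)\le f_i(z)+\delta$ give $u_i(z)\ge-2\delta$. Since $u_i$ is $4$-Lipschitz, $\E_\mu u_i=u_i(p)\ge-6\delta\sqrt d$. Using~\eqref{eq:N},
\[
\E_\mu(u_i)_+=\tfrac12\big(\E_\mu|u_i|+\E_\mu u_i\big)\ge N_i/8-4\delta\sqrt d .
\]
Summing over $i$ and adding $N_0$,
\begin{equation}\label{eq:two}
\E_\mu U\ge(N-\Gamma)/8-4s\delta\sqrt d .
\end{equation}

Third, $U$ is small near the optimum. Let $x\in B^\circ$. The number $f_i(x)+\delta-r_i(x)$ is nonnegative, and by~\eqref{eq:tangent} it is at least $u_i(x)$. Together with~\eqref{eq:chain}, this gives
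\[
\sum_{i=1}^s(u_i(x))_+\le F(x)+s\delta-r(x)\le v-r(x)+\zeta .
\]
Also by~\eqref{eq:chain}, $|u_0(x)|\le v-r(x)+2\zeta$. Averaging over $B^\circ$,
\begin{equation}\label{eq:three}
\E_\nu U\le2\mathcal E .
\end{equation}

The small terms in~\eqref{eq:one} and~\eqref{eq:two} contribute $16\zeta+20s\delta\sqrt d$ in total. By~\eqref{eq:small}, this is at most $\Gamma/8$. So the expression in the large parentheses of~\eqref{eq:drift} is at least
\[
N/8+8\err(z)-2\mathcal E-\Gamma/4 .
\]
The lemma follows because $b/N=D\pi/\Gamma$.
\end{proof}

\begin{lemma}\label{lem:phase}
An idealized phase ends almost surely. Its number $\tau$ of iterations and the error $\mathcal E'$ of the returned reference satisfy
\[
\E\,\mathcal E'\le\frac{\mathcal E+\Gamma}4,\qquad
\E\,\tau\le\frac{16D}{b}\Big(\frac54+\frac{2\mathcal E}\Gamma\Big).
\]
\end{lemma}

\begin{proof}
Let $\pi_t$ and $\err_t$ be the values of $\pi$ and $\err(z)$ in iteration $t$, both taken to be $0$ if $z\notin C$. Fix an integer $m$. Since $\pi_t$ is the conditional probability of stopping in iteration $t$,
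\[
\E\sum_{t\le\min\{\tau,m\}}\pi_t=\Pr(\tau\le m)\le1,
\qquad
\E\sum_{t\le\min\{\tau,m\}}\pi_t\err_t=\E\big[\mathcal E'\,\mathbf 1_{\tau\le m}\big].
\]
The increments of $\Psi$ are bounded, by (F1) and because $N_i\ge4\delta$ and $N\ge\Gamma$. We may therefore sum Lemma~\ref{lem:drift} over these iterations. As $\Psi$ starts at $D$ and stays nonnegative,
\[
\frac b{16}\,\E\min\{\tau,m\}+\frac{8D}\Gamma\,\E\big[\mathcal E'\,\mathbf 1_{\tau\le m}\big]
\le D+\frac D\Gamma\Big(2\mathcal E+\frac\Gamma4\Big).
\]
Both terms on the left are nonnegative. Letting $m\to\infty$ gives the bound on $\E\tau$, and also $\E\mathcal E'\le\mathcal E/4+5\Gamma/32$.
\end{proof}

\paragraph{The whole algorithm.}
We have $|f_i|\le1+\sqrt d$ on $B$. Hence the number $v=s(1+\sqrt d)$ and the constant functions $r_i=-(1+\sqrt d)$ form a reference, whose error is at most $\Gamma_0=5s\sqrt d$.

Let $K=\lceil\log_2(10\Gamma_0/\eps)\rceil=O(L)$. Starting from this reference, run phases $k=0,\dots,K-1$ with scales $\Gamma_k=2^{-k}\Gamma_0$. Each phase uses the reference returned by the previous one. Output the point returned by the last phase. If the total number of iterations would exceed
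\[
T=\lceil520KD/b\rceil=O(dL^2),
\]
stop and report $C=\emptyset$.

Consider the idealized process without this cap, and let $\mathcal E_k$ be the error after $k$ phases. Lemma~\ref{lem:phase} and induction give $\E\mathcal E_k\le\Gamma_k$. In particular $\E\mathcal E_K\le\eps/10$. By~\eqref{eq:gap} and Markov's inequality, the output is $\eps$-approximate with probability at least $9/10$. Lemma~\ref{lem:phase} also shows that each phase has expected length at most $52D/b$. So the cap is exceeded with probability at most $1/10$.

\paragraph{Implementation by binary queries.}
To test whether $z\in C_i$, draw a Gaussian vector $w$ and ask the inner product queries for $w$ and $-w$. Almost surely, both answers are negative exactly when $\cG_i(z)=0$. Step~1 thus takes $2s$ queries.

In step~2, no query is needed if $z\notin B$. Otherwise $g=\cG_i(z)\ne0$ for some known $i$. We find the signs of the coordinates of $g$ with $d$ queries, and a coordinate of largest absolute value with $d-1$ more. We then find the ratio of each other coordinate to that one by binary search. After $O(dL)$ queries we have a unit vector $a$ with $\|a-g/\|g\|\|\le\delta/(2\sqrt d)$, which satisfies the requirement of step~2.

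We apply Lemma~\ref{lem:fd} to each $f_i$ with $\beta=1/(20sT)$. The approximation $\tilde f_i$ is obtained by a fixed binary search with $O(L)$ threshold queries. It is a fixed function, so $h_i$ is determined by $z$ whether or not it is read.

For step~3, draw $m$ independent points $x^1,\dots,x^m$ from $\mu$ and set
\[
N_i=4\delta+\frac2m\sum_{j=1}^m\big|\hat h_i(x^j)-r_i(x^j)\big| .
\]
On the event of Lemma~\ref{lem:fd}, each absolute value is within $2\delta$ of $|u_i(x^j)|$. By (F2) and Bernstein's inequality, the average of the $|u_i(x^j)|$ lies between $\frac12\E_\mu|u_i|$ and $2\E_\mu|u_i|$ with probability at least $1-2e^{-\Omega(m)}$. When both events occur, \eqref{eq:N} holds. We choose $m=O(L)$ so that the second event fails with probability at most $\beta$.

By a union bound, the real and idealized processes agree during the first $T$ iterations except with probability $2sT\beta=1/10$. The algorithm therefore succeeds with probability at least $7/10$.

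It remains to count queries. Step~3 uses $O(TsL)=O(sdL^3)$ function values in total. Steps~4 and~5 read at most $T+Ks=O(dL^2+sL)$ tangent planes, at $d+1$ values each. Each value costs $O(L)$ threshold queries. Steps~1 and~2 use $O(T(s+dL))$ inner product queries. The total is $O((sd+d^2)L^4)$.

If subgradients are available, let $h_i$ be the exact tangent plane returned by the oracle at $z$. Reading it takes one full first-order query. Lemma~\ref{lem:fd} shows that $\hat h_i$ still approximates it as required, so the rest of the proof is unchanged. \qed

\subsection{Proof of Theorem~\ref{thm:linear-lb}}

By scaling, take $R=1$ and $M=5\sqrt{sd}$, so that $\eps\le d\sqrt s/5$. Let $f_i(x)=\ip{a_i}x$, where the $a_i$ are independent standard Gaussian vectors, and let $a=\sum_ia_i$. By Markov's inequality applied to $\sum_i\|a_i\|^2$, all the $f_i$ are $M$-Lipschitz with probability at least $24/25$.

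Fixing the random choices of an algorithm, we obtain a deterministic algorithm that makes at most $Q$ queries, outputs $\hat x\in[-1,1]^d$, and succeeds with probability at least $0.64$. Let $\Pi$ be its transcript. Each query concerns one piece, so the $a_i$ remain independent given $\Pi$. Write $\bar a_i=\E[a_i\mid\Pi]$ and $\bar a=\sum_i\bar a_i$. Conditional independence gives
\[
\E\|\bar a\|^2=sd-\sum_i\E\tr\Cov(a_i\mid\Pi)=\sum_i\E\|\bar a_i\|^2 .
\]
Since $\hat x$ is determined by $\Pi$ and $\|\hat x\|^2\le d$, it follows that
\begin{equation}\label{eq:second}
\E\ip a{\hat x}^2\le d\sum_i\E\|\bar a_i\|^2+\sum_i\E\big[\hat x^{\top}\Cov(a_i\mid\Pi)\,\hat x\big].
\end{equation}

In model (i), each answer is a linear measurement of one $a_i$. The matrices $\Cov(a_i\mid\Pi)$ are then orthogonal projections whose ranks sum to at least $sd-Q$. The right side of~\eqref{eq:second} is at most $dQ+sd$.

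In model (ii), let $H_i$ be the relative entropy of the conditional law of $a_i$ with respect to its prior. Then $\sum_i\E H_i$ is the mutual information between $\Pi$ and the instance, which is at most $Q$. For a unit vector $w$, apply the entropy inequality
\[
\E[\psi(a_i)\mid\Pi]\le H_i+\ln\E e^{\psi(a_i)}
\]
to multiples of $\ip\cdot w$ and to $\ip\cdot w^2/4$. This gives $\|\bar a_i\|^2\le2H_i$ and $\E[\ip{a_i}w^2\mid\Pi]\le4H_i+2$. The right side of~\eqref{eq:second} is at most $6dQ+2sd$.

In both models, then,
\[
\Pr\big(|\ip a{\hat x}|\ge d\sqrt s/2\big)\le\frac{24Q}{sd}+\frac8d .
\]
The optimal value is $-\|a\|_1$, and $\E\|a\|_1=d\sqrt{2s/\pi}$. By Chebyshev's inequality, $\|a\|_1\ge0.7\,d\sqrt s$ with probability $1-O(1/d)$. On that event, success forces $\ip a{\hat x}\le-d\sqrt s/2$. Hence $24Q/(sd)\ge0.64-O(1/d)$. \qed

\subsection{Proof of Theorem~\ref{thm:calls}}

By scaling, take $R=1$ and $M=2$, so that $\eps\le1/(4d)$. For a large absolute constant $c_2$, set
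\[
\theta=c_2\sqrt{\ln(sd)/d},\qquad k=\lfloor1/(3\theta)\rfloor,\qquad\gamma=k^{-1/2},\qquad\eta=2\theta^2k\gamma .
\]
The assumptions on $s$ and $d$ ensure $1\le k\le\sqrt d\le d/2$. Consequently $\eta\le\gamma/(4k)$ and $\eps\le\gamma/(4k)$.

\paragraph{The instance.}
Let $v_1,\dots,v_k$ be a uniformly random orthonormal system. Independently, let the \emph{owners} $o_0,\dots,o_{k-1}$ be independent and uniform in $\{1,\dots,s\}$. Define the \emph{links}
\[
\ell_0(x)=\gamma-\ip{v_1}x,\qquad\ell_j(x)=\ip{v_j-v_{j+1}}x\quad(1\le j<k),
\]
and, for $0\le j\le k$, the \emph{walls}
\[
W_j(x)=\max\big\{\ip ux:\ \|u\|\le1,\ |\ip u{v_l}|\le\theta\text{ for all }l\le j\big\}.
\]
Let
\[
f_i^{(j)}=\max\Big(\{\eta,\ 2\theta W_j\}\cup\{\ell_l:\ l<j,\ o_l=i\}\Big),\qquad f_i=f_i^{(k)} .
\]
These functions are convex and $2$-Lipschitz. The oracle returns a subgradient of the first term that attains the maximum, in the order $\eta,2\theta W_j,\ell_0,\ell_1,\dots$. For a wall it uses the maximizer $u$ of least norm.

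At the unit vector $\gamma\sum_jv_j$, every link vanishes and $2\theta W_k\le\eta$. Hence $F^\star=s\eta$. An $\eps$-approximate solution $x$ must therefore have $f_i(x)\le\eta+\eps\le\gamma/(2k)$ for all $i$. The links sum to $\gamma-\ip{v_k}x$, so such a solution satisfies
\begin{equation}\label{eq:solution}
\ip{v_k}x\ge\gamma/2>\theta W_k(x).
\end{equation}

\paragraph{A simulated oracle.}
Fix the random choices of an algorithm that makes $Q\le sk/80$ queries. We run it against a simulated oracle that keeps a \emph{level} $j$, initially $0$. On a query $(i,x)$, this oracle increases $j$ by one for as long as $j<k$ and $o_j=i$. It then answers according to $f_i^{(j)}$.

Consider a query $(i,x)$ answered at level $j$. Let $P$ be the orthogonal projection onto the complement of $v_1,\dots,v_j$, and let $u$ be the maximizer of least norm for $W_j(x)$. Call the query \emph{typical} if
\[
|\ip u{v_l}|\le\theta\quad\text{and}\quad|\ip x{v_l}|\le\theta\|Px\|\qquad\text{for all }l>j .
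\]
Define typicality of the output point in the same way, using the final level.

Condition on the owners. The event that a given query is answered at level $j$ depends only on $v_1,\dots,v_j$, and on that event so do $x$ and $u$. Given $v_1,\dots,v_j$, each later $v_l$ is uniform on the unit sphere of a subspace of dimension at least $d/2$. Each of the inequalities above therefore fails with probability at most $2e^{-\theta^2d/4}$. There are at most $2k(Q+1)$ of them. For large $c_2$, all queries and the output are typical with probability at least $9/10$.

For a typical query, $u$ is feasible in the definition of $W_k(x)$. Hence $W_k(x)=W_j(x)$, and $u$ is also the maximizer of least norm for $W_k(x)$. Moreover $W_j(x)\ge\|Px\|$, so every link with $l>j$ satisfies
\[
\ell_l(x)\le2\theta\|Px\|\le2\theta W_k(x).
\]
The link $\ell_j$, if it exists, is not owned by $i$. The simulated answer is therefore the true answer. So when all queries are typical, the simulated and true runs coincide. If the output $x$ is also typical and the final level is below $k$, then $|\ip{v_k}x|\le\theta W_k(x)$, and the algorithm fails by~\eqref{eq:solution}.

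\paragraph{Reaching level $k$ is slow.}
When level $j$ is entered, $o_j$ is uniform and has not been examined. Until it is hit, the answers do not otherwise depend on it. Call level $j$ \emph{short} if it is left within its first $s/20$ comparisons with $o_j$. This has probability at most $1/20$. By Markov's inequality, fewer than $k/2$ levels are short with probability at least $9/10$.

Only the first comparison at a level can come from a query made at an earlier level. Leaving a level that is not short thus takes more than $s/20-1\ge s/40$ new queries. So with probability at least $9/10$, level $k$ is not reached within $sk/80$ queries. The algorithm succeeds with probability at most $1/5$. Since $k=\Omega(\sqrt{d/\log(sd)})$, the theorem follows. \qed

\subsection{Proof of Corollary~\ref{cor:mixed}}

Let $\Lambda=n+\log(2sdMR^2/\eps)$. The function
\[
\varphi(x)=\min_{y\in[-R,R]^d}\sum_if_i(x,y)
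\]
is convex and $sM$-Lipschitz on $\R^n$. To evaluate it, run the algorithm of Theorem~\ref{thm:main} $O(\Lambda)$ times and keep the best output. This gives $\varphi(x)$ and a corresponding $y$ to accuracy $2^{-O(\Lambda)}\eps$, with failure probability $2^{-\Omega(\Lambda)}$, for any desired constants in the exponents. One evaluation costs $(sd+d^2)\Lambda^{O(1)}$ threshold queries.

Start with $S=\Z^n\cap[-R,R]^n$. By the integer centerpoint theorem~\cite{BO}, there is a point $\hat x\in\Z^n\cap[-R,R]^n$ such that every closed halfspace containing $\hat x$ contains at least $2^{-n}|S|$ points of $S$. Evaluate $\varphi(\hat x)$ and record the solution found.

Next apply Lemma~\ref{lem:fd}, rescaled and with a sufficiently small $\delta$, to $\varphi$ at $\hat x$. With $n+1$ further evaluations it gives an affine function $h$ such that $h\le\varphi+\eps/4$ on $[-R,R]^n$ and $h(\hat x)\ge\varphi(\hat x)-\eps/4$. Delete from $S$ every $x$ with $h(x)\ge h(\hat x)$. Each deleted point satisfies $\varphi(x)\ge\varphi(\hat x)-\eps/2$.

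After $O(2^nn\log(2R+1))$ repetitions, $S$ is empty, and the best recorded solution is $\eps$-approximate. A union bound over all evaluations and all applications of Lemma~\ref{lem:fd} completes the proof. \qed

\end{document}
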